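\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{framed}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Split}{\mathrm{Split}}
\newcommand{\defi}{\mathrm{def}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\fyes}{\bs{f}_{yes}}
\newcommand{\fno}{\bs{f}_{no}}

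\begin{document}

\title{Boolean function monotonicity testing requires\\
$\tilde\Omega(n^{1/2})$ adaptive and $\Omega(n^{1/2})$ non-adaptive queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for an absolute constant $\eps_0>0$ and all $n^{-1/2}\le\eps\le\eps_0$, testing whether an
$n$-variable Boolean function is monotone or $\eps$-far from monotone takes
$\Omega(\sqrt n/(\eps\log^2 n))$ adaptive queries and $\Omega(\sqrt n/\eps^2)$ non-adaptive queries, even with
two-sided error. The best earlier adaptive bound was $\Omega(n^{1/2-c})$, for a distance parameter that
vanishes with $c$ \cite{CCC25}. The non-adaptive bound has no logarithmic loss, and gives the
$\Omega(n^{1/2})$ lower bound conjectured in \cite{CDST15}. We also give an adaptive tester that makes
$O(\sqrt n\log^2 n/\eps)$ queries. Together with the tester of \cite{KMS18}, these results determine both query
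complexities up to logarithmic factors in this range of $\eps$.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

A function $f:\zo^n\to\zo$ is \emph{monotone} if $f(x)\le f(y)$ whenever $x\preceq y$ coordinatewise. It is
\emph{$\eps$-far from monotone} if every monotone function disagrees with it on more than an $\eps$ fraction of
the inputs. We study the number of queries needed by the following kind of algorithm.
\begin{quote}
{\it An \emph{$\eps$-tester} is a randomized algorithm that queries values of an unknown $f$. It must accept
each monotone $f$, and reject each $f$ that is $\eps$-far from monotone, with probability at least $2/3$.}
\end{quote}
A tester is \emph{non-adaptive} if it chooses all its queries before seeing any answer, and \emph{one-sided} if
it never rejects a monotone function. All lower bounds in this paper allow two-sided error.

The problem is due to Goldreich et al.~\cite{GGL00}, who gave an $O(n/\eps)$-query tester. After improvements
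in \cite{CS13,CST14}, Khot, Minzer and Safra \cite{KMS18} obtained a one-sided non-adaptive tester with
$\tilde O(\sqrt n/\eps^2)$ queries. Chakrabarty and Seshadhri \cite{CS19} showed that adaptive testers can do
better on functions of small total influence.

Lower bounds have mostly been studied for constant $\eps$. For non-adaptive testers, Fischer et
al.~\cite{FLN02} proved $\Omega(\sqrt n)$ with one-sided error and $\Omega(\log n)$ with two-sided error. The
two-sided bound was raised to $\tilde\Omega(n^{1/5})$ in \cite{CST14}, and then to $\Omega(n^{1/2-c})$ for every
$c>0$ by Chen, De, Servedio and Tan \cite{CDST15}, who conjectured that $\Omega(n^{1/2})$ is the right bound.
Chen, Waingarten and Xie \cite{CWX17} came within a polylogarithmic factor of it. For adaptive testers, Belovs
and Blais \cite{BB16} proved $\tilde\Omega(n^{1/4})$, and \cite{CWX17} proved $\tilde\Omega(n^{1/3})$. The
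strongest result we know of is that of Chen, Chen, Cui, Pires and Stockwell \cite{CCC25}: for every $c>0$ there
is an $\eps_c>0$ such that adaptive $\eps_c$-testers need $\Omega(n^{1/2-c})$ queries. They also prove
$\tilde\Omega(\sqrt n)$ for testers with a constant number of rounds of adaptivity. Their $\eps_c$ tends to $0$
with $c$, so their work leaves open the possibility that every fixed $\eps$ admits an adaptive tester with
$n^{1/2-\Omega(1)}$ queries.

Our main result rules this out and replaces the loss of $n^c$ by $\log^2 n$.

\begin{theorem}\label{thm:adaptive}
There is an absolute constant $\eps_0>0$ such that for all $n^{-1/2}\le\eps\le\eps_0$, every adaptive
$\eps$-tester for monotonicity of $f:\zo^n\to\zo$ makes $\Omega\big(\sqrt n/(\eps\log^2 n)\big)$ queries.
\end{theorem}

For non-adaptive testers we remove the logarithmic factors entirely and gain a second factor of $1/\eps$.

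\begin{theorem}\label{thm:nonadaptive}
For all $n^{-1/2}\le\eps\le\eps_0$, every non-adaptive $\eps$-tester for monotonicity of $f:\zo^n\to\zo$ makes
$\Omega(\sqrt n/\eps^2)$ queries.
\end{theorem}

Taking $\eps=\eps_0$ gives the lower bound conjectured in \cite{CDST15}. Theorem~\ref{thm:nonadaptive} matches
\cite{KMS18} in both parameters up to logarithmic factors. The weaker dependence on $\eps$ in
Theorem~\ref{thm:adaptive} is necessary:

\begin{theorem}\label{thm:upper}
For all $n\ge2$ and $\eps\in(0,1)$ there is a one-sided adaptive $\eps$-tester for monotonicity of
$f:\zo^n\to\zo$ that makes $O(\sqrt n\log^2 n/\eps)$ queries.
\end{theorem}

Thus for $n^{-1/2}\le \eps\le\eps_0$, up to factors polylogarithmic in $n$, the adaptive query complexity is
$\sqrt n/\eps$ and the non-adaptive query complexity is $\sqrt n/\eps^2$. We do not determine the logarithmic
factors. In particular, it remains open whether adaptive testers need $\Omega(\sqrt n)$ queries for constant
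$\eps$, and whether $O(\sqrt n)$ queries suffice in either model.

As in \cite{CST14,CDST15}, the lower bounds extend to hypergrids. Here the extension costs nothing.

\begin{corollary}\label{cor:grid}
For every $k\ge2$, Theorems~\ref{thm:adaptive} and~\ref{thm:nonadaptive} also hold for functions
$\{1,\dots,k\}^n\to\zo$, with constants independent of $k$.
\end{corollary}

\subsection{Previous work: the \cite{CCC25} lower bound}\label{sec:prev}

The hard functions of \cite{CST14,CDST15} are regular halfspaces, which are easy for adaptive testers
\cite{BB16}. The adaptive lower bounds instead descend from Talagrand's random DNFs \cite{Tal96}. Such a DNF was
used in \cite{BB16}, a two-level version in \cite{CWX17}, and a multilevel version in \cite{CCC25}, which is our
starting point.

In \cite{CCC25} the edges of a tree of depth $\ell$ carry random terms and clauses of size $\sqrt n$, on
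alternate levels. An input \emph{activates} an edge if it satisfies the term or falsifies the clause. It moves
down from the root as long as exactly one outgoing edge is active, and the inputs that arrive at a given leaf
form a \emph{cell}. A yes-function is a random constant on each cell. A no-function is $x_s$ or $1-x_s$ on each
cell, where $s$ is one secret coordinate shared by all cells. To tell the two apart, a tester must query two
points of one cell that differ at $s$. So it is enough to show that few coordinates are \emph{dangerous}, meaning
that they vary among the queries in some cell.

Consecutive levels constrain the ones and the zeros of the queries that pass through them. From this,
\cite{CCC25} derive a lower bound of $n^{1/2-\Theta(1/\ell)}$, up to logarithmic factors. One would like to take
$\ell\approx\log n$. But at each level only a constant fraction of the inputs activate exactly one edge, so the
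cells cover a $2^{-\Theta(\ell)}$ fraction of the cube, and the distance to monotonicity shrinks accordingly.

We keep from \cite{CCC25} the alternating tree, the shared secret coordinate, the dangerous set, and the idea of
combining the constraints of two consecutive levels. We change the definition of the cells and the analysis.

\subsection{Our approach and techniques}

\noindent{\bf (1): Cells from monotone formulas.} We read the tree as a monotone AND/OR formula. Most of its
leaves are constants, and a few are auxiliary variables. An input belongs to the cell of the variable $h_u$ if
substituting it into the formula leaves exactly the function $h_u$. An input in a cell may now activate many
paths. Monotonicity of the formula alone makes different cells incomparable.

\medskip\noindent{\bf (2): Branching at the critical rate.} If a gate has a Poisson number of active children
with mean $\lambda$, the distribution of its value evolves from level to level by the map
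$p\mapsto e^{-\lambda p}$. At $\lambda=e$ the fixed point $1/e$ has derivative $-1$. This is the threshold known
from the Karp--Sipser algorithm \cite{KS81} and from games on Galton--Watson trees \cite{HM21}. At this rate the
effect of the auxiliary variables survives $\ell$ levels, and the cells have measure $\Omega(1/\ell)$ in the
relevant layers. Two more levels, shaped like the tribes function \cite{BL85}, raise this to a constant. The
price is that terms and clauses must be shorter by a factor of about $\ell^2$. This is the source of the
$\log^2 n$ in Theorem~\ref{thm:adaptive}.

\medskip\noindent{\bf (3): A union bound in place of conditioning.} The distribution of such a formula
conditioned on a tester's answers is complicated, and we never analyze it. We show that a \emph{fixed} set of $q$
queries has a large dangerous set with probability far below $2^{-q}$. The proof is a first moment calculation
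combined with a heavy--light decomposition \cite{ST83}. A decision tree of depth $q$ can produce at most $2^q$
query sets, so a union bound handles adaptivity.

\medskip\noindent{\bf (4): Averaging over the length of terms.} Against non-adaptive testers two levels suffice,
as in \cite{CWX17}. By the Margulis--Russo formula \cite{Mar74,Rus81}, the expected size of the dangerous set is
at most the derivative, with respect to the density of the terms and clauses, of a quantity between $0$ and $q$.
Choosing that density at random gives a bound with no logarithm. For the dependence on $\eps$ we place the cells
in a randomly located band of $\Theta(\eps\sqrt n)$ layers. Confining violations to a band of layers goes back to
\cite{FLN02}; see also \cite{BCGM12,KMS18} for lower bounds against the restricted class of pair testers.

\medskip\noindent{\bf (5): Finding the band.} An adaptive tester can locate such a band by binary search, and
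Theorem~\ref{thm:upper} shows that this saving is available for every function. Its proof uses the directed
isoperimetric inequality of \cite{KMS18,PRW22} and a variant of the notion of persistence from \cite{KMS18}.
Binary search was used for monotonicity testing in \cite{BB16,CS19}.

\subsection{Organization}

Section~\ref{sec:dist} defines the hard distributions and reduces both lower bounds to estimates on the dangerous
set. Section~\ref{sec:warmup} proves Theorem~\ref{thm:nonadaptive}. Section~\ref{sec:critical} constructs the
deep formulas, Section~\ref{sec:danger} bounds their dangerous sets, and Section~\ref{sec:together} deduces
Theorem~\ref{thm:adaptive} and Corollary~\ref{cor:grid}. Section~\ref{sec:tester}, which can be read on its own,
proves Theorem~\ref{thm:upper}.

\section{Preliminaries}

We write $[a:b]=\{a,\dots,b\}$ and $[n]=[1:n]$, and we use boldface for the main random objects. The Hamming
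weight of $x$ is $|x|$. For $\calP\subseteq\zo^n$, let $\Split(\calP)$ be the set of coordinates on which two
points of $\calP$ differ.

A pair $x\preceq y$ is \emph{violating} if $f(x)=1$ and $f(y)=0$. It is a \emph{violated edge} if in addition
$|y|=|x|+1$. A monotone function must differ from $f$ on at least one point of each violating pair. So $r$
disjoint violating pairs force at least $r$ changes.

We need two standard facts. The first follows from Stirling's formula, and the second can be found in
\cite{LP17}.

\begin{fact}\label{fact:binom}
For all $n\ge1$ and all $j$, we have $\binom nj\le 2^n/\sqrt n$. There is a constant $c_0>0$ such that for all
large $n$, all $p\in[1/2,2/3]$ and all integers $j$ with $|j-pn|\le2\sqrt n$,
\[(1-p)\cdot\Pr[\mathrm{Bin}(n-1,p)=j]\ge c_0/\sqrt n .\]
\end{fact}

\begin{fact}\label{fact:poisson}
For each label in a finite set, create an independent Poisson number of items with that label. Give each item an
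independent random mark. A \emph{class} is a set of (label, mark) pairs.
\begin{enumerate}
\item The numbers of items in pairwise disjoint classes are independent Poisson variables.
\item For any classes $E_1,\dots,E_r$, the expected number of $r$-tuples of distinct items whose $i$-th member is
in $E_i$ for all $i$ equals the product, over $i$, of the expected number of items in $E_i$.
\end{enumerate}
\end{fact}

Section~\ref{sec:tester} uses the robust directed Talagrand inequality. It was proved in
\cite[Theorem~1.9]{KMS18} with a logarithmic loss, which was removed in \cite[Theorem~2.7]{PRW22}.

\begin{theorem}[\cite{KMS18,PRW22}]\label{thm:kms}
There is a constant $c_1>0$ with the following property. Let $f:\zo^n\to\zo$ be $\eps$-far from monotone. Assign
each violated edge arbitrarily to one of its endpoints, and let $k(z)$ be the number of edges assigned to $z$.
Then $\E[\sqrt{k(\bs z)}]\ge c_1\eps$ for a uniformly random $\bs z\in\zo^n$.
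\end{theorem}

\section{The $\calD_{yes}$ and $\calD_{no}$ distributions}\label{sec:dist}

Throughout Sections~\ref{sec:dist}--\ref{sec:together} we assume $n^{-1/2}\le\eps\le\eps_0$ and set
\[
\gamma=e^{-8},\qquad w=\Big\lceil \frac{4\eps\sqrt n}{c_0\gamma}\Big\rceil=\Theta(\eps\sqrt n).
\]
We take $\eps_0$ small enough that $w\le\sqrt n$ and that $n\ge\eps_0^{-2}$ is large. A \emph{center} is an
integer $m$ with $|m-n/2|\le\sqrt n$. Its \emph{band} is $\calB=\{x\in\zo^n: m-w\le|x|\le m+w\}$.

\subsection{From cells to functions}

\begin{definition}\label{def:cells}
A \emph{cell system} consists of a center and a finite family $(\calH_u)_{u\in U}$ of subsets of its band, called
\emph{cells}, such that
\[
x\preceq z\preceq y,\quad x\in\calH_u,\quad y\in\calH_v\qquad\Longrightarrow\qquad u=v\ \text{ and }\ z\in\calH_u .
\]
In particular the cells are disjoint. A random cell system is \emph{dense} if, conditioned on any value of the
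center, each hypercube edge with both endpoints in $\calB$ lies inside some cell with probability at least
$\gamma$. The \emph{dangerous set} of a query set $\calX\subseteq\zo^n$ is
\[D(\calX)=\bigcup_{u\in U}\Split(\calX\cap\calH_u).\]
\end{definition}

A random cell system defines distributions $\calD_{yes}$ and $\calD_{no}$ as follows. Draw the cell system,
independent uniform bits $(\bs b_u)_{u\in U}$, and an independent uniform $\bs s\in[n]$. For $x\in\calH_u$ put
\[
\fyes(x)=\bs b_u\qquad\text{and}\qquad \fno(x)=\bs b_u\oplus x_{\bs s}.
\]
If $x$ is in no cell, both functions equal $1$ when $x\succeq x'$ for some point $x'$ of some cell, and both
equal $0$ otherwise.

\begin{lemma}\label{lem:far}
The function $\fyes$ is always monotone. If the cell system is dense, then $\fno$ is $\eps$-far from monotone
with probability at least $\gamma/4$.
\end{lemma}

\begin{proof}
Suppose $x\preceq y$ and $\fyes(x)=1$. Then some point $x'\preceq x$, possibly $x$ itself, lies in a cell. If $y$
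is in no cell, then $\fyes(y)=1$. If $y\in\calH_u$, then Definition~\ref{def:cells} applied to
$x'\preceq x\preceq y$ gives $x\in\calH_u$, so $\fyes(y)=\fyes(x)=1$.

For the second part, condition on the center and on $\bs s=s$. The edges in direction $s$ with both endpoints in
$\calB$ are disjoint. By Fact~\ref{fact:binom} with $p=1/2$, there are at least $(2wc_0/\sqrt n)\cdot2^n$ of
them. Such an edge is violated if it lies inside a cell $\calH_u$ with $\bs b_u=1$, which has probability at
least $\gamma/2$. The fraction of these edges that are violated lies in $[0,1]$ and has mean at least $\gamma/2$,
so it is at least $\gamma/4$ with probability at least $\gamma/4$. In that case the distance to monotonicity is
at least $\gamma wc_0/(2\sqrt n)\ge2\eps$.
\end{proof}

\begin{proposition}\label{prop:yao}
Fix a dense random cell system, and suppose there is an $\eps$-tester with $q_0$ queries. Then there is a
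deterministic algorithm with $O(q_0)$ queries, non-adaptive if the tester is, whose query set $\bs\calX$ on input
$\fyes$ satisfies $\E|D(\bs\calX)|\ge\gamma n/8$.
\end{proposition}

\begin{proof}
Reduce the error of the tester to $\gamma/16$ by a constant number of repetitions. By Lemma~\ref{lem:far} it then
accepts $\fyes$ with probability at least $1-\gamma/16$, and $\fno$ with probability at most
$1-\gamma/4+\gamma/16$. So some fixing of its coins gives a decision tree with
\[
\Pr[\text{accept }\fyes]-\Pr[\text{accept }\fno]\ge\gamma/8 .
\]
Condition on the cell system and on $\bs s=s$. Consider a root-to-leaf path of the decision tree whose query set
$\calX$ has $s\notin D(\calX)$. On each nonempty set $\calX\cap\calH_u$ the coordinate $x_s$ takes a single value
$a_u$. Replacing $\bs b_u$ by $\bs b_u\oplus a_u$ preserves the distribution of the bits, so $\fyes$ and $\fno$
follow this path with the same probability. Hence the difference above is at most $\Pr[\bs s\in D(\bs\calX)]$.
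This equals $\E|D(\bs\calX)|/n$, because $\bs s$ is independent of the cell system and of $\fyes$.
\end{proof}

\subsection{Cells from random formulas}\label{sec:formula}

The construction has the following parameters: a center $m$, a depth $d$, a density $\alpha>0$, rates
$\lambda_1,\dots,\lambda_d>0$, and probabilities $\sigma,\tau$ with $\sigma+\tau\le1$. Put $\eta=\alpha w$. For
$j\in[d]$ define
\[
\begin{array}{lll}
A_j(x)=\{i:x_i=1\}, & m_j=m & \text{if $j$ is even,}\\[0.3ex]
A_j(x)=\{i:x_i=0\}, & m_j=n-m\quad & \text{if $j$ is odd.}
\end{array}
\]
We grow a random tree from a root of height $d$, with all choices independent.
\begin{itemize}
\item A node of height $j\ge1$ is a \emph{gate}. For each $S\subseteq[n]$ it has a Poisson number of children
with \emph{label} $S$, with mean $\lambda_je^{-\alpha m_j}(e^\alpha-1)^{|S|}$. Its children have height $j-1$.
\item A node $u$ of height $0$ is a \emph{leaf}. With probability $\sigma$ it holds its own Boolean variable
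$h_u$. With probability $\tau$ it holds the constant $0$. Otherwise it holds the constant $1$.
\end{itemize}
The tree is finite almost surely. Let $U$ be the set of leaves holding variables. For $x\in\zo^n$ and
$h\in\zo^U$, the value $F_v(x,h)$ of a leaf $v$ is its variable or constant. The value of a gate $v$ of height
$j$ is
\[
F_v=\bigvee_c\Big(F_c\wedge\bigwedge_{i\in S_c}x_i\Big)\quad\text{($j$ even)},\qquad\quad
F_v=\bigwedge_c\Big(F_c\vee\bigvee_{i\in S_c}x_i\Big)\quad\text{($j$ odd)},
\]
where $c$ ranges over the children of $v$ and $S_c$ is the label of $c$. Every $F_v$ is monotone in $(x,h)$.

Call a child $c$ of $v$ \emph{active} at $x$ if $S_c\subseteq A_j(x)$. Then $v$ computes the OR (for even $j$) or
the AND (for odd $j$) of its active children. By the binomial theorem, the expected number of children of $v$
whose label is contained in a given set $A$ is
\begin{equation}\label{eq:Lambda}
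\Lambda_j(A)=\lambda_je^{\alpha(|A|-m_j)} .
\end{equation}
We abbreviate $\Lambda_j(x)=\Lambda_j(A_j(x))$, and note that
\begin{equation}\label{eq:drift}
\lambda_je^{-\eta}\le\Lambda_j(x)\le\lambda_je^{\eta}\qquad\text{for all }x\in\calB .
\end{equation}

Let $F$ be the value of the root. For $u\in U$ define
\[
\calH_u=\big\{x\in\calB:\ F(x,h)=h_u\text{ for all }h\in\zo^U\big\}.
\]

\begin{lemma}\label{lem:system}
The sets $\calH_u$ form a cell system. If $x\in\calH_u$, then every non-root node on the path from the root to
$u$ is active at $x$.
\end{lemma}

\begin{proof}
Let $x\preceq z\preceq y$ with $x\in\calH_u$ and $y\in\calH_v$. Then $z\in\calB$, and
$h_u=F(x,h)\le F(z,h)\le F(y,h)=h_v$ for all $h$. This forces $u=v$ and $F(z,h)=h_u$. If some node on the path to
$u$ is inactive at $x$, then $F(x,\cdot)$ does not depend on $h_u$, so $x\notin\calH_u$.
\end{proof}

We next give a criterion for denseness. Say that a node is \emph{idle} on $(x,h)$ if its height is even and its
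value is $0$, or its height is odd and its value is $1$. In both cases a gate is idle exactly when none of its
active children is idle. A node is \emph{surely idle} at $x$ if it is idle for all $h$, and \emph{possibly idle}
at $x$ if it is idle for some $h$. Let $p_j^-(x)$ and $p_j^+(x)$ be the respective probabilities for a node of
height $j$.

A gate is surely idle if and only if no active child is possibly idle. Since different children depend on
disjoint sets of variables $h_u$, it is possibly idle if and only if no active child is surely idle. We apply
Fact~\ref{fact:poisson}, with the subtree below a child as its mark, and obtain
\begin{equation}\label{eq:rec}
p_0^-=\tau,\qquad p_0^+=\tau+\sigma,\qquad p_j^{\pm}(x)=\exp\big(-\Lambda_j(x)\,p_{j-1}^{\mp}(x)\big).
\end{equation}

\begin{lemma}\label{lem:edge}
Any two points $x\preceq y$ of $\calB$ lie in a common cell with probability at least
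\[
\sigma\prod_{j=1}^d\Big(\lambda_je^{-\eta}\min_{z\in\calB}p_j^-(z)\Big).
\]
\end{lemma}

\begin{proof}
Call a node $v$ \emph{transparent} if its subtree contains some $u\in U$ with $F_v(x,h)=F_v(y,h)=h_u$ for all
$h$. Let $t_j$ be the probability of this at height $j$. Then $t_0=\sigma$, and we must bound $t_d$ from below.

Fix a gate $v$ of height $j$. Let $(z,z')=(y,x)$ if $j$ is even and $(z,z')=(x,y)$ if $j$ is odd. Then
$A_j(z')\subseteq A_j(z)$, so every child that is active at $z'$ is active at $z$. Call a child \emph{relevant}
if it is active at $z$ and possibly idle at $z$. Call it \emph{good} if it is active at $z'$ and transparent. A
transparent node takes both values at $z$ as $h$ varies, so every good child is relevant.

Suppose that $v$ has exactly one relevant child $c$, and that $c$ is good. If $j$ is even, every other child that
is active at $y$ has value $0$ at $y$ for all $h$, and hence also at $x$ by monotonicity. If $j$ is odd, every
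other child that is active at $x$ has value $1$ at $x$ for all $h$, and hence also at $y$. In both cases $v$
copies the value of $c$ at both $x$ and $y$. So $v$ is transparent.

The number of good children and the number of other relevant children are independent Poisson variables. The
first has mean $\Lambda_j(z')t_{j-1}$, and the two means add up to $\Lambda_j(z)p_{j-1}^+(z)$. Therefore, by
(\ref{eq:drift}) and (\ref{eq:rec}),
\[
t_j\ \ge\ \Lambda_j(z')\,t_{j-1}\exp\big(-\Lambda_j(z)p_{j-1}^+(z)\big)\ \ge\ \lambda_je^{-\eta}\,p_j^-(z)\,t_{j-1}.\qedhere
\]
\end{proof}

\section{Warmup: an $\Omega(\sqrt n/\eps^2)$ non-adaptive lower bound via depth two}\label{sec:warmup}

In this section we take $d=2$, $\lambda_1=\lambda_2=1$, $\sigma=1$ and $\tau=0$. We draw $m$ uniformly from the
set of all centers, and independently draw $\alpha$ uniformly from $[1/(2w),1/w]$. Then $\eta\le1$, so
(\ref{eq:drift}) and (\ref{eq:rec}) give $p_j^-(z)\ge e^{-e}$ for $j=1,2$ and $z\in\calB$. The bound in
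Lemma~\ref{lem:edge} is at least $e^{-2-2e}\ge\gamma$, so the cell system is dense.

\begin{lemma}\label{lem:russo}
For every fixed $\calX\subseteq\zo^n$ and every center $m$, we have
$\E\big[|D(\calX)|\ \big|\ m\big]\le 2w\,|\calX\cap\calB|$.
\end{lemma}

\begin{proof}
Let $\calY=\calX\cap\calB$, and fix $\alpha$ for now. Suppose a leaf $u$ has label $T$ and its parent has label
$S$. By Lemma~\ref{lem:system}, $\calH_u$ is contained in
\[
\calC(S,T)=\{x:\ x_i=1\text{ for all }i\in S\text{ and }x_i=0\text{ for all }i\in T\},
\]
which is empty unless $S$ and $T$ are disjoint. For disjoint $S,T$ with union $M$, the expected number of such
leaves is
\[
e^{-\alpha m}(e^\alpha-1)^{|S|}\cdot e^{-\alpha(n-m)}(e^\alpha-1)^{|T|}
=(1-e^{-\alpha})^{|M|}(e^{-\alpha})^{n-|M|}.
\]
This is $\Pr[\bs M_\alpha=M]$, where $\bs M_\alpha$ contains each $i\in[n]$ independently with probability
$1-e^{-\alpha}$. Summing over leaves gives
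\begin{equation}\label{eq:sumleaves}
\E\big[|D(\calX)|\ \big|\ m,\alpha\big]\le
\E\Big[\sum_{S\subseteq\bs M_\alpha}\big|\Split\big(\calY\cap\calC(S,\bs M_\alpha\setminus S)\big)\big|\Big].
\end{equation}

Let $N(M)$ be the number of distinct restrictions of points of $\calY$ to $M$. The nonempty sets
$\calY\cap\calC(S,M\setminus S)$ are the $N(M)$ classes of points with a common restriction. Adding a coordinate
$i\notin M$ divides a class in two exactly when $i$ varies on that class. So the right side of
(\ref{eq:sumleaves}) equals
\[
\E\Big[\sum_{i\notin\bs M_\alpha}\big(N(\bs M_\alpha\cup\{i\})-N(\bs M_\alpha)\big)\Big]
=\sum_{i=1}^ne^{-\alpha}\,\E\big[N(\bs M_\alpha\cup\{i\})-N(\bs M_\alpha\setminus\{i\})\big]
=\frac{\mathrm{d}}{\mathrm{d}\alpha}\E[N(\bs M_\alpha)].
\]
The last step is the chain rule, as $\E[N(\bs M_\alpha)]$ is multilinear in the $n$ inclusion probabilities.
Since $0\le N\le|\calY|$, the average of this derivative over an interval of length $1/(2w)$ is at most
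$2w|\calY|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonadaptive}]
Given a non-adaptive tester with $q_0$ queries, Proposition~\ref{prop:yao} yields a fixed set $\calX$ of size
$O(q_0)$ with $\E|D(\calX)|\ge\gamma n/8$. There are at least $\sqrt n$ centers, and each point lies in the band
of at most $2w+1\le3w$ of them. So Lemma~\ref{lem:russo} gives
\[
\gamma n/8\le 2w\cdot\frac{3w}{\sqrt n}\cdot|\calX| .
\]
Hence $q_0=\Omega(n^{3/2}/w^2)=\Omega(\sqrt n/\eps^2)$.
\end{proof}

\section{Deep formulas at the critical rate}\label{sec:critical}

For the adaptive lower bound we use the construction of Section~\ref{sec:formula} with $m=\lfloor n/2\rfloor$ and
\begin{equation}\label{eq:params}
\begin{gathered}
\ell=2\lceil\log_2n\rceil,\qquad d=\ell+2,\qquad \delta=\frac1{16\ell},\qquad
\alpha=\frac{\delta^2}{w},\qquad \tau=\frac1e,\qquad\sigma=\frac\delta e,\\
\lambda_1=\dots=\lambda_\ell=e,\qquad\lambda_{\ell+1}=e\ell,\qquad\lambda_{\ell+2}=e^\ell .
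\end{gathered}
\end{equation}
Thus $\eta=\delta^2$ and $d\eta\le1/2$. We may assume $\ell\ge4$.

\begin{proposition}\label{prop:dense}
With the parameters \emph{(\ref{eq:params})}, the random cell system is dense.
\end{proposition}

\begin{proof}
Fix $z\in\calB$ and write $p_j^\pm=p_j^\pm(z)$. By (\ref{eq:drift}), $\Lambda_j(z)=\lambda_je^{\xi_j}$ with
$|\xi_j|\le\delta^2$.

\smallskip\noindent\emph{Heights up to $\ell$.} Write $p_j^\pm=\exp(-1+\theta_j^\pm)$ and let
$\rho_j=\max\{|\theta_j^-|,|\theta_j^+|\}$. We claim that
\begin{equation}\label{eq:theta}
\rho_j\le\delta+10j\delta^2\le2\delta\qquad\text{for all }j\in[0:\ell].
\end{equation}
The second inequality holds because $10\ell\delta\le1$. We prove the first by induction. For $j=0$ we have
$\theta_0^-=0$ and $\theta_0^+=\ln(1+\delta)\le\delta$. For $j\in[\ell]$, the recursion (\ref{eq:rec}) reads
\[
\theta_j^\pm=1-\exp\big(\theta_{j-1}^\mp+\xi_j\big).
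\]
The argument of the exponential has absolute value at most $\rho_{j-1}+\delta^2\le3\delta$. Since
$|1-e^t|\le|t|+t^2$ for $|t|\le1$, we get $\rho_j\le\rho_{j-1}+\delta^2+9\delta^2$. This proves
(\ref{eq:theta}). In particular $\lambda_jp_j^-\ge e^{-2\delta}$ for $j\in[\ell]$.

\smallskip\noindent\emph{Height $\ell+1$.} Here $-\ln p_{\ell+1}^\pm=\ell\exp(\theta_\ell^\mp+\xi_{\ell+1})$,
which differs from $\ell$ by at most $6\delta\ell=3/8$. So
\[
e^{-\ell-3/8}\le p_{\ell+1}^\pm\le e^{-\ell+3/8}.
\]

\noindent\emph{Height $\ell+2$.} Here $-\ln p_{\ell+2}^-\le e^{\ell+\eta}\,p_{\ell+1}^+\le e$, so
$p_{\ell+2}^-\ge e^{-e}$.

\smallskip
These estimates hold for every $z\in\calB$. So the bound in Lemma~\ref{lem:edge} is at least
\[
\frac\delta e\cdot e^{-d\eta}\cdot e^{-2\delta\ell}\cdot\big(e\ell\cdot e^{-\ell-3/8}\big)\cdot\big(e^\ell\cdot e^{-e}\big)
=\frac1{16}\,e^{-d\eta-1/2-e}\ge\frac{e^{-1-e}}{16}\ge\gamma.\qedhere
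\]
\end{proof}

\section{A tail bound for the dangerous set}\label{sec:danger}

We keep the parameters (\ref{eq:params}). The goal of this section is the following.

\begin{proposition}\label{prop:tail}
Let $1\le q\le n$, and let $\calX$ be a fixed set of at most $q$ points. Then
\[\Pr\big[\,|D(\calX)|>20q/\alpha\,\big]\le e^{-\ell q}.\]
\end{proposition}

We record how the points of $\calX$ are routed to their cells by a combinatorial pattern. Section~\ref{sec:heavy}
shows that a large dangerous set forces this pattern to have large \emph{deficiency}. Section~\ref{sec:first}
shows that patterns of large deficiency are unlikely to appear in the formula.

\subsection{Patterns and their deficiency}\label{sec:heavy}

\begin{definition}
A \emph{pattern} is a rooted unordered tree $\calT$ with all leaves at depth $d$, together with a nonempty set
$\calP_v\subseteq\calX\cap\calB$ for each node $v$, such that the sets at the children of each internal node $v$
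partition $\calP_v$. Leaves have height $0$ and the root has height $d$. For a non-root node $v$ whose parent has
height $j$, put
\[
A_v=\bigcap_{x\in\calP_v}A_j(x)\qquad\text{and}\qquad\defi(v)=m_j+w-|A_v| .
\]
Since $\calP_v\subseteq\calB$, we have $\defi(v)\ge0$. The \emph{deficiency} $\defi(\calT)$ is the sum of
$\defi(v)$ over all non-root nodes. We write $D(\calT)$ for the union of $\Split(\calP_u)$ over the leaves $u$ of
$\calT$.

An \emph{embedding} of $\calT$ in the formula is an injective map on nodes that sends the root to the root,
preserves the parent relation, and sends each non-root node $v$ to a node whose label is contained in $A_v$.
\end{definition}

\begin{lemma}\label{lem:pattern}
If $D(\calX)\ne\emptyset$, then some pattern $\calT$ with $D(\calT)=D(\calX)$ has an embedding.
\end{lemma}

\begin{proof}
Let $\calT$ be the union of the paths in the formula from the root to the leaves $u\in U$ with
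$\calX\cap\calH_u\neq\emptyset$. Let $\calP_v$ be the union of $\calX\cap\calH_u$ over such leaves $u$ in the
subtree of $v$. The cells are disjoint, so this is a pattern, and $D(\calT)=D(\calX)$. By Lemma~\ref{lem:system}
each non-root node $v$ is active at every point of $\calP_v$. So the inclusion map is an embedding.
\end{proof}

\begin{lemma}\label{lem:heavy}
Every pattern satisfies $|D(\calT)|\le(4/\ell)\cdot\defi(\calT)$.
\end{lemma}

\begin{proof}
Let $v$ be a node at depth at least $2$, with parent $v'$. Recall that $\emptyset\ne\calP_v\subseteq\calP_{v'}$
and that the definition of $A_j$ alternates with $j$. So one of $A_v,A_{v'}$ consists of coordinates equal to $1$
throughout $\calP_v$, and the other of coordinates equal to $0$ throughout $\calP_v$. These two sets are disjoint
from each other and from $\Split(\calP_v)$. As $m_j+m_{j+1}=n$, it follows that
\begin{equation}\label{eq:two}
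|\Split(\calP_v)|\le n-|A_v|-|A_{v'}|\le\defi(v)+\defi(v').
\end{equation}

Call such a node $v$ \emph{heavy} if $|\calP_v|>|\calP_{v'}|/2$. Each node has at most one heavy child. A
root-to-leaf path has $\ell+1$ nodes at depth at least $2$. At most $\log_2q\le\ell/2$ of them are not heavy,
since each such node at least halves the set. So every root-to-leaf path contains at least $\ell/2$ heavy nodes.

A coordinate in $\Split(\calP_u)$, for a leaf $u$, lies in $\Split(\calP_v)$ for every $v$ on the path to $u$.
Combining this with (\ref{eq:two}),
\[
\frac\ell2\,|D(\calT)|\le\sum_{v\text{ heavy}}|\Split(\calP_v)|\le\sum_{v\text{ heavy}}\big(\defi(v)+\defi(v')\big)\le2\,\defi(\calT).
\]
The last step holds because each node appears at most once as $v$ and at most once as $v'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tail}}\label{sec:first}

\begin{claim}\label{clm:count}
There are at most $e^{\ell q}$ patterns.
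\end{claim}

\begin{proof}
Describe a pattern by going through the points of $\calX$ in a fixed order. A point is either omitted, or is the
first point included, or is included after some other point. In the last case its root-to-leaf path is determined
by the lowest node that it shares with an earlier point. That node is specified by the earlier point and a height
in $[0:d]$. So there are at most $2+(q-1)(d+1)\le q(\ell+3)$ choices per point. Finally, $q\le n\le e^{\ell/2}$,
and $\ell+3\le e^{\ell/2}$ for $\ell\ge4$.
\end{proof}

\begin{claim}\label{clm:embed}
A fixed pattern $\calT$ has an embedding with probability at most $\exp(3\ell q-\alpha\,\defi(\calT))$.
\end{claim}

\begin{proof}
Suppose a node of $\calT$ of height $j$ has children $v_1,\dots,v_r$, and consider a gate of height $j$. By
Fact~\ref{fact:poisson} and (\ref{eq:Lambda}), the expected number of $r$-tuples of distinct children of the gate
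whose labels are contained in $A_{v_1},\dots,A_{v_r}$, respectively, is $\prod_i\Lambda_j(A_{v_i})$. Given the
labels, the subtrees below distinct children are independent, and their distribution does not depend on the
labels. By induction on the height, the expected number of embeddings is therefore
\[
\prod_{v\ne\text{root}}\Lambda_{j(v)}(A_v)=e^{-\alpha\,\defi(\calT)}\prod_{v\ne\text{root}}\lambda_{j(v)}e^{\eta},
\]
where $j(v)$ is the height of the parent of $v$. The pattern has at most $q$ nodes at each height, and every
factor $\lambda_je^\eta$ is at least $1$. So the last product is at most
\[
\Big(\prod_{j=1}^d\lambda_je^\eta\Big)^q=\big(e^{2\ell+1+d\eta}\,\ell\big)^q\le e^{3\ell q}.
\]
The claim follows from Markov's inequality.
\end{proof}

If $|D(\calX)|>20q/\alpha$, then by Lemmas~\ref{lem:pattern} and~\ref{lem:heavy} some pattern of deficiency more
than $5\ell q/\alpha$ has an embedding. By the two claims, this has probability at most
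$e^{\ell q}\cdot e^{3\ell q-5\ell q}=e^{-\ell q}$. This proves Proposition~\ref{prop:tail}.\qed

\section{Putting all the pieces together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
Suppose there is an $\eps$-tester with $q_0$ queries, and use the cell system with parameters (\ref{eq:params}).
By Propositions~\ref{prop:dense} and~\ref{prop:yao}, there is a decision tree of depth $q=O(q_0)$ whose query set
$\bs\calX$ on $\fyes$ satisfies $\E|D(\bs\calX)|\ge\gamma n/8$. If $q>n$ we are done, because
$n\ge\sqrt n/\eps$. So assume $1\le q\le n$.

The decision tree has at most $2^q$ root-to-leaf paths. Each path has a fixed set of at most $q$ queries, which
does not depend on the formula, and $\bs\calX$ is always one of these sets. By Proposition~\ref{prop:tail} and a
union bound,
\[
\Pr\big[\,|D(\bs\calX)|>20q/\alpha\,\big]\le(2e^{-\ell})^q\le2/n^2 .
\]
Since $|D(\bs\calX)|\le n$ always, and $1/\alpha=256\ell^2w$, we conclude that
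\[
\gamma n/8\le\E|D(\bs\calX)|\le5120\,\ell^2wq+1 .
\]
Hence $q_0=\Omega\big(n/(\ell^2w)\big)=\Omega\big(\sqrt n/(\eps\log^2n)\big)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grid}]
Define $\phi:[k]^n\to\zo^n$ by $\phi(z)_i=1$ if and only if $z_i>k/2$. For uniform $\bs z$, the bits of
$\phi(\bs z)$ are independent with mean $p=\lceil k/2\rceil/k\in[1/2,2/3]$. Repeat both constructions with centers
within $\sqrt n$ of $pn$ in place of $n/2$, and use the functions $\fyes\circ\phi$ and $\fno\circ\phi$. The first
is monotone, and a query to $f\circ\phi$ is simulated by one query to $f$.

The location of the centers was used only in the distance bound of Lemma~\ref{lem:far}. In that proof, give each
edge $(x,y)$ in direction $s$ the weight $\Pr[\phi(\bs z)=x]$, where $x$ is its lower endpoint. By
Fact~\ref{fact:binom}, the edges inside $\calB$ have total weight at least $2wc_0/\sqrt n$. As before, with
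probability at least $\gamma/4$ the violated ones have total weight at least $2\eps$. For each violated edge
$(x,y)$, pair every $z\in\phi^{-1}(x)$ with the point obtained by adding $\lfloor k/2\rfloor$ to $z_s$. That point
lies in $\phi^{-1}(y)$. This gives at least $2\eps k^n$ disjoint violating pairs for $\fno\circ\phi$.
\end{proof}

\section{A matching adaptive tester}\label{sec:tester}

We now prove Theorem~\ref{thm:upper}. The idea is as follows. If $y$ is the upper endpoint of many violated edges,
then a walk down from $y$ should find a violation. The longer $f$ stays constant along such walks, the longer a
walk we can afford, and the more likely it is to cross one of these edges. When only short walks are available, we
can arrange that $f$ also changes value shortly above $y$. Binary search then finds $y$ much more often than
uniform sampling does, and the two effects balance.

\subsection{Setup: chains, persistence and binary search}

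A \emph{chain} is a sequence $\pi=(\pi_0\preceq\dots\preceq\pi_n)$ with $|\pi_j|=j$. Put $f_\pi(j)=f(\pi_j)$ for
$j\in[0:n]$, $f_\pi(j)=0$ for $j<0$, and $f_\pi(j)=1$ for $j>n$. Given $z$, let $\bs\pi$ be a uniformly random
chain through $z$. The \emph{persistence} $L(z)$ is the least $L\in\{1,2,4,\dots\}$ such that
\[
\Pr[f_{\bs\pi}(|z|+L)=1]\ge\tfrac12\quad\text{if }f(z)=0,\qquad\quad
\Pr[f_{\bs\pi}(|z|-L)=0]\ge\tfrac12\quad\text{if }f(z)=1 .
\]
Thus $L(z)\le2^K$, where $K=\lceil\log_2(n+1)\rceil$. Let $k_f(y)$ be the number of violated edges $(x,y)$ with
upper endpoint $y$ and $L(y)\le L(x)$.

Let $f^*(z)=1-f(\bar z)$, where $\bar z$ is the bitwise complement of $z$. Complementation preserves persistence,
and it maps violating pairs of $f$ to violating pairs of $f^*$, exchanging the upper and lower points. Assign a
violated edge $(x,y)$ of $f$ to $y$ if $L(y)\le L(x)$, and to $x$ otherwise. In the second case the edge is
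counted by $k_{f^*}(\bar x)$. So if $f$ is $\eps$-far from monotone, Theorem~\ref{thm:kms} gives
\begin{equation}\label{eq:tal}
\E\Big[\sqrt{k_f(\bs z)}\Big]+\E\Big[\sqrt{k_{f^*}(\bs z)}\Big]\ge c_1\eps .
\end{equation}

\begin{lemma}\label{lem:down}
Suppose $k=k_f(y)\ge1$. Let $L=L(y)$ and $t=\lfloor L/2\rfloor+1$. Then $t\le|y|$, and a uniformly random chain
through $y$ satisfies
\[
\Pr[f_{\bs\pi}(|y|-t)=1]\ge\tfrac1{16}\min\{1,kL/n\}.
\]
\end{lemma}

\begin{proof}
Let $I$ be the set of directions of the $k$ edges. Fix $i\in I$ and let $x$ be the lower endpoint of the
corresponding edge. The number $t-1$ is either $0$ or a power of two smaller than $L(x)$. So clearing $t-1$ random
ones of $x$ gives a point with value $1$ with probability more than $1/2$. In particular $t-1\le|x|$.

Let $\bs R$ be a uniformly random set of $t$ ones of $y$, and let $G$ be the event that clearing them gives a
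point with value $1$. We have shown that $\Pr[G\mid i\in\bs R]\ge1/2$ for all $i\in I$. Let
$\bs Z=|\bs R\cap I|$ and $\mu=\E[\bs Z]=kt/|y|\ge kL/(2n)$. Distinct coordinates both lie in $\bs R$ with
probability at most $(t/|y|)^2$, so $\E[\bs Z^2]\le\mu+\mu^2$. By Cauchy--Schwarz,
\[
\mu/2\le\E[\bs Z\cdot\mathbf 1_G]\le\sqrt{(\mu+\mu^2)\Pr[G]} .
\]
Hence $\Pr[G]\ge\mu/(4+4\mu)\ge\min\{1,\mu\}/8$.
\end{proof}

\emph{Binary search} on a function $g:[0:n]\to\zo$ starts with $(lo,hi)=(-1,n+1)$. While $hi-lo>1$, it probes
$j=\lfloor(lo+hi)/2\rfloor$, and sets $lo=j$ if $g(j)=0$ and $hi=j$ otherwise. It returns $lo$. For $a\in[0:n]$,
the run on $g(j)=\mathbf 1[j>a]$ returns $a$. Let $Q(a)$ be the set of $O(\log n)$ levels probed in that run.

\begin{claim}\label{clm:search}
Let $0\le a<b\le n+1$. Suppose $g(j)=0$ for all $j\in Q(a)$ with $j\le a$, and $g(j)=1$ for all $j\in Q(b-1)$ with
$j\ge b$. Then binary search on $g$ returns a value in $[a:b-1]$.
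\end{claim}

\begin{proof}
Suppose it returns $r<a$. Consider the first probe $j\in Q(a)$ at which this run and the run defining $Q(a)$
receive different answers. The run that receives $1$ returns a value less than $j$, and the other returns a value
at least $j$. So $g(j)=1$ and $j\le a$, a contradiction. If $r>b-1$, comparing with the run defining $Q(b-1)$
gives in the same way some $j\in Q(b-1)$ with $g(j)=0$ and $j\ge b$.
\end{proof}

\subsection{The tester and its analysis}

In the following procedure, queries at levels outside $[0:n]$ are skipped.

\begin{framed}
\noindent\textsf{Test}$(f)$:
\begin{enumerate}
\item Draw $L$ uniformly from $\{1,2,4,\dots,2^K\}$, and let $t=\lfloor L/2\rfloor+1$.
\item Draw a uniform point and a uniform chain through it. Let $a$ be the weight of the point, and let
$b=\min\{a+L,n+1\}$. Query the chain at the levels in $Q(a)\cup Q(b-1)\cup\{a-t,a,b\}$.
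\item Draw a new uniform chain $\pi'$, and let $r$ be the result of binary search on $f_{\pi'}$. Draw $a'$
uniformly from $[r-L+1:r]$. If $a'\ge0$, select the point $\pi'_{a'}$, draw a new uniform chain through it, and
query that chain at levels $a'$ and $a'-t$.
\item Reject if the queried points include a violating pair.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:test}
\emph{\textsf{Test}}$(f)$ rejects with probability at least $\E\big[\sqrt{k_f(\bs z)}\big]\big/\big(128(K+1)\sqrt n\big)$.
\end{lemma}

\begin{proof}
Fix $y$ with $k=k_f(y)\ge1$, and condition on $L=L(y)$. Let $E_y$ be the event that Step~2 draws the point $y$ and
its queries include a violating pair. Let $E_y'$ be the event that Step~3 selects $y$ and its last two queries
form a violating pair. We claim that
\begin{equation}\label{eq:pery}
\Pr[E_y\mid L=L(y)]+\Pr[E_y'\mid L=L(y)]\ge\frac{2^{-n}}{64}\min\Big\{1,\frac k{\sqrt n}\Big\}\ge\frac{2^{-n}}{64}\sqrt{\frac kn}.
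\end{equation}
The second inequality holds because $1\le k\le n$. For the first, let $\beta$ be the probability that the queries
of Step~2 include a violating pair, given that it draws $y$. Then $E_y$ has probability $2^{-n}\beta$. If
$\beta\ge1/4$ we are done. If $L\ge\sqrt n$, then Lemma~\ref{lem:down} gives
$\beta\ge\frac1{16}\min\{1,k/\sqrt n\}$, and again we are done.

So assume $\beta<1/4$ and $L<\sqrt n$. Let $a=|y|$ and $b=\min\{a+L,n+1\}$. By Fact~\ref{fact:binom}, the chain
$\pi'$ passes through $y$ with probability $1/\binom na\ge2^{-n}\sqrt n$. Given this, it is a uniform chain
through $y$. By the definition of $L(y)$, we then have $f_{\pi'}(b)=1$ with probability at least $1/2$. With
probability more than $3/4$, $\pi'$ has no violating pair at the levels listed in Step~2.

With probability at least $1/4$ both of these happen. Since $f_{\pi'}(a)=0$ and $f_{\pi'}(b)=1$, the hypothesis of
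Claim~\ref{clm:search} then holds, so $r\in[a:a+L-1]$. Step~3 then selects $y$ with probability $1/L$. By
Lemma~\ref{lem:down}, the probability of $E_y'$ is at least
\[
2^{-n}\sqrt n\cdot\frac1{4L}\cdot\frac1{16}\min\Big\{1,\frac{kL}n\Big\}
=\frac{2^{-n}}{64}\min\Big\{\frac{\sqrt n}L,\frac k{\sqrt n}\Big\}
\ge\frac{2^{-n}}{64}\min\Big\{1,\frac k{\sqrt n}\Big\}.
\]
This proves (\ref{eq:pery}).

The event $L=L(y)$ has probability $1/(K+1)$. The events $E_y$ are pairwise disjoint, as are the events $E_y'$,
and each of them causes rejection. Summing (\ref{eq:pery}) over $y$ and dividing by $2(K+1)$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
One round runs \textsf{Test}$(f)$ and \textsf{Test}$(f^*)$, and uses $O(\log n)$ queries to $f$. It never rejects a
monotone $f$. If $f$ is $\eps$-far from monotone, then by (\ref{eq:tal}) and Lemma~\ref{lem:test} it rejects with
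probability $\Omega(\eps/(\sqrt n\log n))$. So $O(\sqrt n\log n/\eps)$ independent rounds suffice.
\end{proof}

\end{document}
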